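# The top cohomology of congruence subgroups of Chevalley groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rational cohomology, in the virtual cohomological dimension, of every congruence subgroup of a simply connected Chevalley group over a number field. It is built from the quotient of the Tits building and from cusp forms on Levi factors of rank at most two. For principal congruence subgroups of $\mathrm{SL}_n(\mathbb Z)$ this answers a problem going back to Lee and Szczarba, for all $n$ and all levels. If the field has infinitely many units, no cusp forms occur, and the isomorphism conjectured by Lee and Szczarba holds rationally for every congruence subgroup.

## 1. Introduction

Let $F$ be a number field with ring of integers $\mathcal O$ and class number $h$. Let $G$ be a split, simply connected, semisimple group over $F$, with simple roots $\Delta$ and rank $r=|\Delta|\ge1$. Let $\mathcal B$ be its Tits building and $\mathrm{St}=\widetilde H_{r-1}(\mathcal B)$. Let $D$ be the symmetric space of $G_\infty=G(F\otimes\mathbb R)$.

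A congruence subgroup $\Gamma\subset G(F)$ has virtual cohomological dimension $\nu=\dim D-r$. Borel–Serre duality [BS] gives
$$H^\nu(\Gamma;\mathbb C)^*\cong \operatorname{Hom}_\Gamma(\mathrm{St},\mathbb C)\cong H^r_c(\Gamma\backslash D;\mathbb C),$$
and a natural map
$$\mathrm{LS}\colon H^\nu(\Gamma;\mathbb Q)\cong(\mathrm{St}\otimes\mathbb Q)_\Gamma\longrightarrow \widetilde H_{r-1}(\Gamma\backslash\mathcal B;\mathbb Q).$$
In 1976 Lee and Szczarba [LSz] conjectured that the integral version of this map computes the top cohomology of the principal congruence subgroup $\Gamma_n(p)\subset \mathrm{SL}_n(\mathbb Z)$. This is false in general, and the problem of determining the top cohomology has remained open.

### Previous results

* Ash [As] and Lee–Schwermer [LSch] found additional classes for $n=3$. Miller–Patzt–Putman [MPP] proved that for $\Gamma_n(p)$ the map is surjective, and injective exactly when $p\le5$. For $p\ge7$ they obtained lower bounds.
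* Pal [Pa] proved surjectivity for principal congruence subgroups of prime level in $\mathrm{SL}_n(\mathcal O)$, with $\mathcal O$ Euclidean. Pal also proved bijectivity when the image of $\mathcal O^\times$ has index at most $2$ in the units of the residue field. Capovilla-Searle [CS] proved surjectivity at prime level for $\mathrm{Sp}_{2n}(\mathbb Z)$. Scalamandre [Sc] computed the multiplicity of the finite Steinberg representation for $\mathrm{SL}_n$. Abdelnaim [Ab] studied Hecke congruence subgroups.
* Church–Farb–Putman [CFP] proved $\dim H^\nu(\mathrm{SL}_n\mathcal O)\ge(h-1)^{n-1}$, and vanishing when $h=1$ and $F$ has a real place. Brück–Himes [BH] proved $\dim H^\nu(\mathrm{Sp}_{2n}\mathcal O)\ge(h-1)^n$. Miller–Patzt–Wilson–Yasaki [MPWY] found classes over $\mathbb Q(\sqrt d)$ for $d=-43,-67,-163$, leaving $d=-19$ open.
* Brück–Santos Rego–Sroka [BSS] proved $H^\nu(G(\mathcal O);\mathbb Q)=0$ for Euclidean $\mathcal O$ outside types $G_2,F_4,E_8$. Gentili [Ge] added these types. Deng [De] proved the Church–Farb–Putman vanishing conjecture for $\mathrm{SL}_n(\mathbb Z)$ by automorphic methods.

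### New results

For $I\subset\Delta$, let $P_I=L_IN_I$ be the standard parabolic subgroup. Write $G_I=[L_I,L_I]=\prod_C G_C$, where $C$ runs over the set $\pi_0(I)$ of connected components of $I$.

Call a module over a subgroup $P\subset G(F)$ *smooth* if each vector is fixed by $P\cap\Gamma$ for some congruence subgroup $\Gamma$. For a smooth $P_I(F)$-module $M$, let $\operatorname{Ind}_{P_I}M$ be the space of $P_I(F)$-equivariant functions $G(F)\to M$ that are right invariant under some congruence subgroup. Then
$$(\operatorname{Ind}_{P_I}M)^\Gamma=\bigoplus_{g\in P_I(F)\backslash G(F)/\Gamma}M^{P_I(F)\cap g\Gamma g^{-1}},\tag{1}$$
a finite sum. On smooth complex modules, both induction and $\Gamma$-invariants are exact.

For $S\subset \Delta$ put
$$\mathcal C_S=\bigotimes_{C\in\pi_0(S)}\ \varinjlim_{\Gamma_C}H^{|C|}_{\rm cusp}(\Gamma_C;\mathbb C),$$
where $\Gamma_C$ runs over the congruence subgroups of $G_C(F)$. Thus $\mathcal C_\emptyset=\mathbb C$. Let $S^\perp$ be the set of simple roots orthogonal to $S$. For $T\subset S^\perp$, the group $L_{S\cup T}(F)$ acts on $\mathcal C_S$ by conjugation. Define
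$$V_{S,T}=\operatorname{Ind}_{P_{S\cup T}}\mathcal C_S,\qquad V_S=V_{S,\emptyset}\Big/\sum_{\alpha\in S^\perp}V_{S,\{\alpha\}}.$$

**Theorem A.** *For every congruence subgroup $\Gamma$, the space $H^\nu(\Gamma;\mathbb C)^*$ has a natural increasing filtration with $k$-th graded piece $\bigoplus_{|S|=k}V_S^\Gamma$. The inclusion of the $0$-th piece is dual to $\mathrm{LS}$. Moreover,*
$$\dim H^\nu(\Gamma;\mathbb Q)=\sum_{S\subset\Delta}\ \sum_{T\subset S^\perp}(-1)^{|T|}\dim V_{S,T}^\Gamma .$$

**Theorem B.** *Let $G$ be simple. Then $H^r_{\rm cusp}(\Gamma;\mathbb C)=0$ for all congruence subgroups $\Gamma$, unless*

* *$F=\mathbb Q$ and $G$ is $\mathrm{SL}_2$, $\mathrm{SL}_3$ or $\mathrm{Sp}_4$, or*
* *$F$ is imaginary quadratic and $G=\mathrm{SL}_2$.*

**Corollary C.** *The map $\mathrm{LS}$ is always surjective. If $\mathcal O^\times$ is infinite, it is an isomorphism for every $G$ and $\Gamma$, and*
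$$\dim H^\nu(G(\mathcal O);\mathbb Q)=(h-1)^r.$$

So over these fields the lower bounds of [CFP] and [BH] are exact.

**Corollary D.** *Let $m\ge3$ and $\Gamma(m)=\ker(G(\mathbb Z)\to G(\mathbb Z/m))$. Then*
$$\dim H^\nu(\Gamma(m);\mathbb Q)=\sum_{I\subset\Delta}\Big(\frac{\varphi(m)}2\Big)^{r-|I|}\,[G(\mathbb Z/m):P_I(\mathbb Z/m)]\prod_{C\in\pi_0(I)}\big(e_C+(-1)^{|C|}\big).$$
*Here $e_{A_1}$ is twice the genus of the modular curve $X(m)$. The numbers $e_{A_2}$ and $e_{B_2}$ are the dimensions of $H^2_{\rm cusp}$ of the level $m$ subgroups of $\mathrm{SL}_3(\mathbb Z)$ and $\mathrm{Sp}_4(\mathbb Z)$. All other $e_C$ are $0$.*

Thus the cases $n=2,3$ of the Lee–Szczarba problem determine the answer for all $n$. At level $5$, where $e_{A_1}=e_{A_2}=0$, the formula gives $11$, $621$, $176331$ and $250654141$ for $n=2,3,4,5$. These agree with [MPP, Table 1].

**Corollary E.** *The group $H^\nu(G(\mathcal O);\mathbb Q)$ vanishes for all $G$ if and only if $h=1$ and $F\ne\mathbb Q(\sqrt d)$ for $d=-43,-67,-163$.*

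This settles the case $d=-19$, and it does not assume the generalised Riemann hypothesis.

Our results concern rational coefficients only. The cuspidal dimensions in rank at most two are inputs to the formulas. They cannot be avoided, since they are already part of the top cohomology in those ranks.

### Method

As in [BSS], we start from Borel–Serre duality and work uniformly in the root system. The relations in our answer resemble the cancellation by simple reflections used there. A function on chambers is evaluated on an apartment class by an alternating sum over the Weyl group. If the function is invariant along panels of type $\alpha$, the reflection $s_\alpha$ makes this sum vanish. The quotients $V_S$ impose the same cancellation with cuspidal coefficients, and Theorem A says that there are no other classes and no other relations. Generation by integral apartments, which is used in [BSS] but fails in general, is replaced by an analysis of the reductive Borel–Serre compactification.

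Section 4 builds on ideas of Franke [Fr] and on the classical Bruhat filtration of Borel–Serre and Casselman. Proposition 5.1 is in the spirit of Saper's $\mathcal L$-modules, with a length estimate modelled on [BW, V.3]. Proposition 5.2 is related to work of Rohlfs–Speh [RS] on residual classes.

## 2. Preliminaries

From now on coefficients are complex. The group $G_\infty$ is connected. Choose a maximal compact subgroup $K$ whose Cartan involution preserves the torus $L_{\emptyset,\infty}$, and write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $W$ be the Weyl group, $B=P_\emptyset$, and $\varpi_\alpha$ the fundamental weights.

### Compactifications

We refer to [BS] and [Zu]. There is a horospherical decomposition $D=N_{I,\infty}\times A_I\times D_I$, where $A_I\times D_I$ is the $L_{I,\infty}$-orbit of the base point. The space $D_I$ is the product of a Euclidean space $E_I$, coming from units, and the symmetric space of $G_I$.

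Let $\Gamma$ be neat and $X=\Gamma\backslash D$. Let $\overline X$ be the Borel–Serre compactification. Collapsing the nilmanifold fibres of its faces gives the reductive Borel–Serre compactification $\widehat X=\bigsqcup_I X_I$. Here $X_I$ is a finite disjoint union of arithmetic quotients of $D_I$. Its closure is its own reductive Borel–Serre compactification $\widehat X_I$, and $\widehat X_I\cap\widehat X_J=\widehat X_{I\cap J}$.

For $I\subset J$, let $Z_{I,J}$ be the disjoint union of the closed faces of type $I$ in $\overline X_J$. It fibres over $Z_{I,I}=\overline X_I$, with fibres compact nilmanifolds for $N_I/N_J$. There are compatible maps $Z_{I,J}\to Z_{I',J'}$ for $I\subset I'\subset J'\subset J$.

The images in $L_I(F)$ of the groups $\Gamma\cap P_I(F)$ are cofinal with the products $\Gamma_Z\times\prod_C\Gamma_C$. Here $\Gamma_Z$ is central and acts on $E_I$ as a lattice, and $\Gamma_C$ is a congruence subgroup of $G_C(F)$. This follows from Chevalley's theorem that finite-index subgroups of $\mathcal O^\times$ are congruence subgroups.

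Write $\widehat H_C$ for $\varinjlim_\Gamma H^*(\widehat X)$ formed with the group $G_C$. The Künneth formula gives
$$\varinjlim_\Gamma H^*(\widehat X_I)=\operatorname{Ind}_{P_I}\mathsf h(I),\qquad \mathsf h(I)=\Lambda E_I^*\otimes\bigotimes_{C\in\pi_0(I)}\widehat H_C.\tag{2}$$

### Quoted results

Let $\mathfrak a=X_*(L_\emptyset)\otimes\mathbb R$ and $\|\xi\|=\frac12\sum_{\beta>0}|\beta(\xi)|$. Call $\mu\in\mathfrak a^*$ *small* if $|\mu(\xi)|<\|\xi\|$ for all $\xi\neq0$. Equivalently, $\mu$ lies in the interior of the convex hull of $W\rho$. Exponents are always taken with respect to normalised absolute values. In (Q1)–(Q3), $G$ is simple.

**(Q1)** ([LiS, Theorem 1.8]; the constant $r_G$ there is at least $r$ by [BW, V.3].) Let $j<r$. Then $H^j(\Gamma;\mathbb C)$ is the space of $G_\infty$-invariant $j$-forms on $D$. Also $H^j(\Gamma;Y)=0$ for every nontrivial irreducible finite-dimensional $G_\infty$-module $Y$.

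**(Q2)** ([BW, IV.5, V.2–3].) Let $v$ be archimedean. An irreducible $(\mathfrak g_v,K_v)$-module whose matrix coefficients vanish at infinity has no cohomology in degrees below $r$. By Howe–Moore, this applies to every nontrivial irreducible unitary module.

**(Q3)** (Howe–Moore and [BW, XI.3].) Let $v$ be finite. The real part of the Satake parameter of a nontrivial irreducible unitary spherical representation of $G(F_v)$ is small.

**(Q4)** Every class in the image of $H^*(\widehat X)\to H^*(X)$ is represented by a harmonic $L^2$-form, whose coefficients are automorphic forms in the discrete spectrum. Indeed, the $L^2$-complex is a complex of fine sheaves on $\widehat X$ containing the constants [Zu, §4], so one can apply [BG].

**(Q5)** ([Bo, §5].) Cuspidal cohomology, with any algebraic coefficients, injects into ordinary cohomology. It lies in the image of compactly supported cohomology.

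## 3. Invariant forms

Let $\mathcal I(I)$ be the algebra of $L_{I,\infty}^0$-invariant forms on $D_I$. Then $\mathcal I(I)=\Lambda E_I^*\otimes\bigotimes_C\mathcal I_C$, where $\mathcal I_C$ is the algebra of invariant forms for $G_C$.

**Lemma 3.1.** *Let $\omega\in\mathcal I(\Delta)$ and $\omega_I=\omega|_{D_I}$.*

1. *The restriction of $\omega$ to $A_I\times D_I$ is the pullback of $\omega_I$.*
2. *The form $\omega$ extends smoothly to $\overline X$. Its restriction to the face of $P_I$ is the pullback of $\omega_I$.*

*Proof.* (1) Regard $\omega$ as an invariant form on the compact dual of $D$. For Killing fields we have $\iota_{[Z,Z']}\omega=d\,\iota_Z\iota_{Z'}\omega$. Since $\mathfrak g$ is perfect, every $\iota_Z\omega$ is exact.

Take $Z\in\operatorname{Lie}A_I$. It is central in $\operatorname{Lie}L_{I,\infty}$, so the restriction of $\iota_Z\omega$ to the compact dual of $A_I\times D_I$ is invariant. An exact invariant form on a compact symmetric space is zero. This proves (1).

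(2) The corner coordinates are $t_\alpha=a^{-\alpha}$ for $\alpha\notin I$. By invariance under $N_{I,\infty}A_I$, the form $\omega$ is a sum of terms
$$\prod_\alpha t_\alpha^{m_\alpha}\cdot\theta\wedge\bigwedge_{\alpha\in U}\frac{dt_\alpha}{t_\alpha}\wedge\eta .$$
Here $\eta$ is a form on $D_I$. The form $\theta$ is left invariant on $N_{I,\infty}$, and is dual to a product of root vectors of total $A_I$-weight $\sum m_\alpha\alpha$, with integers $m_\alpha\ge0$.

The terms with $m_\alpha=0$ are exactly those that survive restriction to $A_{\Delta\setminus\alpha}\times D_{\Delta\setminus\alpha}$. By (1), they have $\alpha\notin U$. So there are no poles. On restriction to $t=0$, only the term $\omega_I$ survives. ∎

**Lemma 3.2.** *Invariant forms define injective algebra maps $\mathcal I(I)\to \mathsf h(I)$. They are compatible with restriction to smaller $I$ and with the tensor decomposition (2).*

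*Proof.* Let $\widehat\Omega$ be the sheaf on $\widehat X$ of smooth forms $\eta$ on $\overline X$ whose restriction to each $Z_{I,\Delta}$ is the pullback of a form $\eta_I$ on $\overline X_I$. Filter it by the conditions that $\eta_I=0$ for $|I|<k$.

Compatible forms on the boundary faces of a manifold with corners extend to the manifold. So the graded pieces are the direct images of the sheaves of forms on $\overline X_I$ that restrict to zero on all boundary faces. Each is a soft resolution of the extension by zero of $\mathbb C_{X_I}$. Hence $\widehat\Omega$ is a soft multiplicative resolution of $\mathbb C_{\widehat X}$. The same holds on each $\widehat X_I$, so Lemma 3.1 gives the maps and their compatibilities.

It suffices to prove injectivity for $I=\Delta$. If $\omega\ne0$ is invariant, then $\omega\wedge *\bar\omega$ is a nonzero multiple of the volume form. It gives a nonzero class in $H^d_c(X)$, where $d=\dim X$. This group injects into $H^d(\widehat X)$ because $\dim(\widehat X\setminus X)\le d-2$. So the class of $\omega$ is nonzero. ∎

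## 4. A Solomon–Tits theorem with invariant forms as coefficients

A *diagram* $M$ is a family of vector spaces $M(T)$, $T\subset\Delta$, with transitive maps $M(T)\to M(T')$ for $T'\subset T$. With the usual signs it gives a complex
$$M(\Delta)\to\bigoplus_{|T|=r-1}M(T)\to\dots\to M(\emptyset).$$
Write $H_k(M)$ for the homology at $|T|=k$.

Let $\mathbf 1_J(T)=\mathbb C$ for $T\subset J$ and $\mathbf 1_J(T)=0$ otherwise. Then $H_k(\mathbf 1_J)=0$ for $k>0$. The diagram $\mathbf 1_J$ is projective, because $\operatorname{Hom}(\mathbf 1_J,M)=M(J)$. Call direct sums of such diagrams *free*.

Let $R$ be a finite product of completions of $F$. Let $\chi=(\chi_\alpha)_{\alpha\in\Delta}$ be a family of continuous finite-order characters of $R^\times$. If $\chi_\alpha=1$ for all $\alpha\in T$, let $M_\chi(T)$ be the space of continuous functions on $G(R)$ with
$$f(pg)=\prod_{\alpha\notin T}\chi_\alpha(\varpi_\alpha(p))\,f(g)\qquad(p\in P_T(R)).$$
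Otherwise put $M_\chi(T)=0$. The maps of the diagram are inclusions.

**Lemma 4.1.** *The diagram $M_\chi$ is free.*

*Proof.* All groups in this proof denote $R$-points. List the Bruhat cells $Bw_iB$ in order of nondecreasing length. Let $M^i\subset M_\chi$ consist of the functions vanishing on the closed set $\Omega_i=\bigcup_{j<i}Bw_jB$. Let $J_i$ be the set of $\alpha$ such that $\chi_\alpha=1$ and $s_\alpha w_i>w_i$ in every factor of $R$.

If $T\not\subset J_i$, then either $M_\chi(T)=0$ or $Bw_iB\subset P_T\Omega_i$. In both cases $M^i(T)=M^{i+1}(T)$.

If $T\subset J_i$, then $w_i$ is the unique shortest element of its coset under the Weyl group of $L_T$. So the cell $U_i=B\backslash Bw_iB$ maps homeomorphically onto the complement of $P_T\backslash P_T\Omega_i$ in the compact set $P_T\backslash P_T\Omega_{i+1}$. By Tietze's theorem, restriction identifies $M^i(T)/M^{i+1}(T)$ with the space $C_0(U_i)$ of continuous functions vanishing at infinity. This identification does not depend on $T$.

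Thus $M^i/M^{i+1}\cong\mathbf 1_{J_i}\otimes C_0(U_i)$, and the filtration splits by projectivity. ∎

**Lemma 4.2.** *We have $H_k(\mathbf 1_J\otimes\mathcal I^q)=0$ for $k\ge\max(q,1)$.*

*Proof.* For $T\subset J$, the algebra $\mathcal I(T)$ is the tensor product of $\Lambda E_J^*$ with the corresponding algebra for $G_J$. The case $J=\emptyset$ is trivial. So we may assume $J=\Delta\neq\emptyset$.

Let $\mathcal A^*(T)$ be the complex of $P^0_{T,\infty}$-invariant forms on $D$. The group $P^0_{T,\infty}$ consists of the elements on which every $\varpi_\alpha$, $\alpha\notin T$, is positive at all real places. Therefore
$$\mathcal A^q=\bigoplus_\chi(M_\chi\otimes\Lambda^q\mathfrak p^*)^K,$$
where $R=F\otimes\mathbb R$ and the $\chi_\alpha$ run over the sign characters.

By Lemma 4.1 and averaging over $K$, the diagram $\mathcal A^q$ is a summand of a free diagram. So $H_k(\mathcal A^q)=0$ for $k>0$. Moreover $\mathcal A^0=\mathbf 1_\Delta$ has no homology at all. Hence the total complex, with $\mathcal A^q(T)$ in degree $q-|T|$, has no cohomology in degrees $\le0$.

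Restriction to $A_T\times D_T$ gives a map of diagrams of complexes
$$\mathcal A^*(T)\to\mathcal J^*(T):=\Lambda(\operatorname{Lie}A_T)^*\otimes\mathcal I(T),$$
whose target has zero differential. It is a quasi-isomorphism. Indeed, $\mathcal A^*(T)$ is the relative Lie algebra complex of $P^0_{T,\infty}$. The group $A_T$ acts on this complex semisimply, and trivially on its cohomology. The weight-zero part is $\mathcal J^*(T)$.

It follows that $H_k(\mathcal J^q)=0$ for $k\ge q$. By Lemma 3.1(1), applied to each $G_T$, the diagram $\mathcal I$ is a subdiagram of $\mathcal J$. The ideals generated by $(\operatorname{Lie}A_T)^*$ form a complementary subdiagram. The lemma follows. ∎

**Proposition 4.3.** *Let $\mathcal M_G^q(T)=\operatorname{Ind}_{P_T}\mathcal I^q(T)$. Then $H_k(\mathcal M_G^q)=0$ unless $k<q$ or $k=q=0$.*

*Proof.* Put $P_T(F)^+=P_T(F)\cap P^0_{T,\infty}$. This group acts trivially on $\mathcal I(T)$, and $P_T(F)=P_T(F)^+B(F)$. Let $\mathcal F(T)$ be the space of functions on $P_T(F)^+\backslash G(F)$ that are invariant under some congruence subgroup. Then $\mathcal M^q_G$ is the diagram of invariants of the finite group $B(F)/B(F)^+$ in $\mathcal F\otimes\mathcal I^q$. In particular it is a direct summand.

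Apply strong approximation to $G$ and to $G_TN_T$. It identifies $\mathcal F(T)$ with the smooth functions on $G(\mathbb A_f)$ that are left invariant under $P_T(F)^+$ and $(G_TN_T)(\mathbb A_f)$. The quotient of $\mathbb A_f^\times$ by the closure of the totally positive elements of $F^\times$ is profinite. So the left action of the torus gives $\mathcal F=\bigoplus_\chi\mathcal F_\chi$, indexed by families $\chi=(\chi_\alpha)$ of characters of that quotient.

Fix $\chi$, and let $\Sigma$ be a sufficiently large finite set of finite places. Put $R=\prod_{v\in\Sigma}F_v$, and let $U\subset G(R)$ be compact open. By the Iwasawa decomposition, the invariants of $U\times\prod_{v\notin\Sigma}G(\mathcal O_v)$ in $\mathcal F_\chi$ form the diagram $M_\chi^U$. This is a summand of $M_\chi$.

Thus $\mathcal F$ is a filtered union of summands of free diagrams. Lemma 4.2 completes the proof. ∎

## 5. The cohomology of $\widehat X$ up to degree $r$

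In this section $G$ is simple.

**Proposition 5.1.** *The map $H^j(\widehat X)\to H^j(X)$ is injective for $j\le r$.*

*Proof.* The pairs $I\subset J$ index the faces of the cube $[0,1]^\Delta$. Push the de Rham complexes of the $Z_{I,J}$ forward to $\widehat X$ and form the total complex
$$\mathcal K=\operatorname{Tot}_{I\subset J}\ \Omega_{Z_{I,J}}[-|J\setminus I|].$$
Its differential uses the pullbacks from $(I,J)$ to $(I\setminus\alpha,J)$ and to $(I,J\cup\alpha)$, with the signs of the cellular cochain complex of the cube.

The complex $\mathcal K$ resolves $\mathbb C_{\widehat X}$. To see this, let $x\in X_{I_0}$. The fibre of $Z_{I,J}$ over $x$ is empty unless $I_0\subset I$. In that case it is a nilmanifold for $N_{I_0}/N_J$, independent of $I$. Filter the stalk by $|J|$. The piece for $J$ is acyclic unless $J=I_0$, when the fibre is a point.

Projection onto the term $I=J=\Delta$ induces the map in the proposition. It therefore suffices to show that, on global sections, its kernel has no cohomology in degrees $\le r$. Filter the kernel by $|I|$. The pieces are
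$$\mathcal K_I=\operatorname{Tot}_{J\supset I}\Omega(Z_{I,J})[-|J\setminus I|],\qquad I\ne\Delta .$$

We compute these by pushing forward to $\overline X_I$. Consider tuples $w=(w_\tau)$ in $W$, indexed by the embeddings $\tau\colon F\to\mathbb C$, with each $w_\tau$ shortest in $W_Iw_\tau$. Let $Y_w$ be the irreducible $L_{I,\infty}$-module of highest weight $(w_\tau\rho-\rho)_\tau$. Let $\operatorname{supp}w\subset\Delta$ be the set of simple roots occurring in reduced words for the $w_\tau$.

By the theorems of van Est and Kostant, the fibre cohomology of $Z_{I,J}\to\overline X_I$ is
$$\bigoplus_{\operatorname{supp}w\subset J}Y_w[-\ell(w)].$$
As $J$ grows, the maps are the inclusions of summands. This holds because the corresponding surjections of nilpotent Lie algebras split, and the $Y_w$ are pairwise non-isomorphic. So the contribution of $w$ cancels unless $I\cup\operatorname{supp}w=\Delta$. For the remaining $w$, the group $H^a(X_I;Y_w)$ contributes to $\mathcal K_I$ in degree
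$$a+\ell(w)+|\Delta\setminus I|.\tag{3}$$

Fix such a $w$. Let $I'$ be the union of the components $C$ of $I$ for which $G_{C,\infty}$ acts trivially on $Y_w$. Pass to a finite cover of $X_I$ whose components are products. Then (Q1) and the Künneth formula show that $H^a(X_I;Y_w)=0$ for $a<|I\setminus I'|$.

We claim that $I'\subset\operatorname{supp}w$. Let $C$ be a component of $I'$. Since $\Delta$ is connected, $C$ is adjacent to a root outside $I$. That root lies in $\operatorname{supp}w_\tau$ for some $\tau$. If $C\not\subset\operatorname{supp}w_\tau$, then some $\gamma\in C\setminus\operatorname{supp}w_\tau$ is adjacent to $\operatorname{supp}w_\tau$. Now $\rho-w_\tau\rho$ is a combination of the roots of $\operatorname{supp}w_\tau$ with strictly positive coefficients. So $\langle w_\tau\rho-\rho,\gamma^\vee\rangle>0$. This contradicts the triviality of $Y_w$ on $G_{C,\infty}$ and proves the claim.

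Hence $\ell(w)\ge|I'|+|\Delta\setminus I|$. So (3) is at least $r+|\Delta\setminus I|$, which exceeds $r$. ∎

**Proposition 5.2.** *We have $H^j(\widehat X)=\mathcal I^j(\Delta)$ for $j<r$. The image of $H^r(\widehat X)$ in $H^r(X)$ is $\mathcal I^r(\Delta)\oplus H^r_{\rm cusp}(X)$.*

*Proof.* The first statement follows from Lemma 3.2, Proposition 5.1 and (Q1).

In degree $r$, the image contains $\mathcal I^r(\Delta)$ by Lemma 3.2 and Proposition 5.1. It contains the cuspidal cohomology by (Q5). The sum is direct, because in the limit over $\Gamma$ cuspidal cohomology has no $G(F)$-invariant vectors.

Conversely, represent a class in the image by a harmonic form $\omega$ as in (Q4). After subtracting an invariant form, we may assume that the coefficients of $\omega$ generate a finite sum $\Pi$ of nontrivial discrete automorphic representations. We must show that $\Pi$ is cuspidal.

By strong approximation, every local component of every constituent of $\Pi$ is nontrivial. If $F$ has at least two archimedean places, then (Q2) and the Künneth formula give $\omega=0$. So assume that $F$ has only one.

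Suppose that $\Pi$ is not cuspidal. Choose a proper standard parabolic $P=P_I=LN$ that is minimal among those for which the space $\Pi_P$ of constant terms is nonzero. Then $\Pi_P$ consists of cuspidal automorphic forms on $N(\mathbb A)L(F)\backslash G(\mathbb A)$. So it lies in a finite sum
$$\mathcal W=\bigoplus_{(\sigma,\lambda)}i_P\big(\sigma\otimes e^\lambda\otimes\mathbb C[\mathfrak a_I]\big).$$
Here $i_P$ is normalised induction, $\mathfrak a_I=\mathfrak a^{W_I}$, and $\lambda\in\mathfrak a^*_{I,\mathbb C}$. Each $\sigma$ is a unitary cuspidal representation of $L(\mathbb A)$ trivial on $A_I$. We keep only the summands onto which $\Pi_P$ projects nontrivially.

*Step 1: bounding the exponents.* For each $(\sigma,\lambda)$, some constituent $\pi$ of $\Pi$ is a subquotient of $i_P(\sigma\otimes e^\lambda)$. Choose a finite place $v$ where $\pi$ and $\sigma$ are unramified. Since $\sigma_v$ has unitary central character, the Satake parameter of $\pi_v$ has a representative whose real part restricts to $\operatorname{Re}\lambda$ on $\mathfrak a_I$. By (Q3) there is $c<1$ with
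$$|\operatorname{Re}\lambda(\xi)|\le c\|\xi\|\qquad(\xi\in\mathfrak a_I).$$
In particular $\lambda\neq-\rho_P$.

For any $\xi\in\mathfrak a$, let $\bar\xi\in\mathfrak a_I$ be its average over $W_I$. Since $W_I$ permutes the roots of $N$, convexity gives
$$|\operatorname{Re}\lambda(\xi)|\le c\|\bar\xi\|\le\frac c2\sum_{\beta\text{ in }N}|\beta(\xi)|.$$
Also $|\rho_L(\xi)|\le\frac12\sum_{\beta>0\text{ in }L}|\beta(\xi)|$. The roots of $N$ span $\mathfrak a^*$ because $G$ is simple. Adding the two inequalities shows that $\mu=\operatorname{Re}\lambda-\rho_L$ is small.

*Step 2: the constant term is nonzero in $H^r(\mathfrak g,K;\mathcal W)$.* Since $\sigma_\infty$ is unitary, each $K$-finite matrix coefficient of $i_P(\sigma_\infty\otimes e^\lambda)$ is bounded by a constant times
$$\int_K e^{\langle\operatorname{Re}\lambda+\rho_P,\,H_P(kg)\rangle}\,dk .$$
This is the spherical function with parameter $\mu$. It vanishes at infinity because $\mu$ is small.

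As a $(\mathfrak g,K)$-module, $\mathcal W$ is a union of finite-length modules whose composition factors are subquotients of these induced modules. Hence (Q2) gives $H^{r-1}(\mathfrak g,K;\mathcal W/\Pi_P)=0$. So the map
$$H^r(\mathfrak g,K;\Pi_P)\to H^r(\mathfrak g,K;\mathcal W)$$
is injective.

The constant term $\omega_P$ is nonzero, because its coefficients generate $\Pi_P$. As a quotient of $\Pi$, the module $\Pi_P$ is unitary and is killed by the Casimir operator. So its cochain complex has zero differential. Thus $[\omega_P]\ne0$ in $H^r(\mathfrak g,K;\mathcal W)$.

*Step 3: restricting to the face.* The form $\omega_P$ represents the restriction of $[\omega]$ to
$$H^r(Z_{I,\Delta})=\bigoplus_wH^{r-\ell(w)}(X_I;Y_w);$$
see [Sch, §§1–2].

Compute $H^*(\mathfrak g,K;\mathcal W)$ by Shapiro's lemma and Kostant's theorem [BW, III.2–3]. The group $H^*(\mathfrak a_I;e^\kappa\otimes\mathbb C[\mathfrak a_I])$ is $\mathbb C$ in degree $0$ if $\kappa=0$, and is zero otherwise. So the summand $(\sigma,\lambda)$ contributes exactly the $\sigma$-part of the cuspidal cohomology $H^{*-\ell(w)}_{\rm cusp}(X_I;Y_w)$, for those $w$ such that $A_I$ acts on $Y_w$ by $e^{-\lambda-\rho_P}$.

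By (Q5), it follows that $H^r(\mathfrak g,K;\mathcal W)$ injects into $\varinjlim_\Gamma H^r(Z_{I,\Delta})$. Since $\lambda\ne-\rho_P$, its image lies in the summands with $w\ne1$.

But a class coming from $\widehat X$ restricts on $Z_{I,\Delta}$ to a pullback from $\overline X_I$. Such a class lies in the summand $w=1$. This contradicts Step 2. ∎

## 6. Proof of Theorem A

Let $j\colon X\to\widehat X$ be the inclusion. The Mayer–Vietoris resolution
$$0\to j_!\mathbb C\to\mathbb C_{\widehat X}\to\bigoplus_{|I|=r-1}\mathbb C_{\widehat X_I}\to\dots\to\mathbb C_{\widehat X_\emptyset}\to0\tag{4}$$
and (2) give a spectral sequence of smooth $G(F)$-modules
$$E_1^{p,*}=\bigoplus_{|I|=r-p}\operatorname{Ind}_{P_I}\mathsf h(I)\ \Longrightarrow\ \varinjlim_\Gamma H^{p+*}_c(X).$$

Put $Q_C=\widehat H_C/\mathcal I_C$ and $Q_S=\bigotimes_{C\in\pi_0(S)}Q_C$. By Propositions 5.1 and 5.2, $Q_S$ vanishes in degrees below $|S|$ and equals $\mathcal C_S$ in degree $|S|$.

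**Filtering the first page.** Let $\mathrm{Fil}_s\mathsf h(I)$ be spanned by the pure tensors in (2) whose factors outside the subspaces $\mathcal I_C$ belong to components of total size at most $s$. By Lemma 3.2, restriction preserves this filtration. Its graded pieces are
$$\operatorname{gr}_s\mathsf h(I)=\bigoplus_S\ Q_S\otimes\Lambda E_I^*\otimes\bigotimes_{C\in\pi_0(I\setminus S)}\mathcal I_C,$$
where $S$ runs over the unions of components of $I$ with $|S|=s$. Equivalently, $I=S\cup T$ with $T\subset S^\perp$.

Deleting a root of $S$ lowers the filtration. Deleting a root of $T$ acts by restriction of invariant forms. So $\operatorname{gr}(E_1,d_1)$ is a direct sum of complexes $\mathcal E_S$. By induction in stages,
$$\mathcal E_S=\operatorname{Ind}_{P_{S\cup S^\perp}}\big(Q_S\otimes\Lambda E^*_{S\cup S^\perp}\otimes\mathcal M_{G_{S^\perp}}\big).$$
If $S^\perp=\emptyset$, the last factor is $\mathbb C$.

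Consider the part of $\mathcal E_S$ with $|T|=k$ and with degrees $a,b,q$ in the three factors. Its total degree in the spectral sequence is
$$r+(a-|S|)+b+(q-k).$$
We have $a\ge|S|$. By Proposition 4.3, homology occurs only if $k<q$ or $k=q=0$. So $\mathcal E_S$ has no homology in total degree below $r$. In total degree $r$, homology occurs only for $a=|S|$ and $b=q=k=0$, where it is $V_S$.

The part with $a=|S|$ and $b=q=0$ also gives an exact sequence
$$\dots\to\bigoplus_{|T|=2}V_{S,T}\to\bigoplus_{|T|=1}V_{S,T}\to V_{S,\emptyset}\to V_S\to0.\tag{5}$$

It follows that $E_2$ vanishes in total degree below $r$. The row $E_1^{*,s}$ lies in $\mathrm{Fil}_s$, and its subcomplex $\mathrm{Fil}_{s-1}$ has no homology in total degree $r$. Hence projection to $\operatorname{gr}_s$ gives an injection
$$E_2^{r-s,s}\hookrightarrow\bigoplus_{|S|=s}V_S.\tag{6}$$

**All these classes survive.** Let $|S|=s$. The extension by zero of $\mathbb C_{X_S}$, placed in degree $r-s$, is a subcomplex of the resolution (4). So the image of $H^s_c(X_S)\to H^s(\widehat X_S)$ consists of permanent cycles.

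By (Q5), every element of $\mathcal C_S$ is represented by a compactly supported class, since the factor coming from $E_S$ is a compact torus. Thus permanent cycles surject onto $V_{S,\emptyset}$, and hence onto $V_S$.

So (6) is an isomorphism, and all later differentials out of $E_2^{r-s,s}$ vanish. Incoming differentials vanish because $E_2$ is zero in total degree $r-1$. Therefore $E_\infty^{r-s,s}=\bigoplus_{|S|=s}V_S$. Taking $\Gamma$-invariants gives the filtration, and (5) gives the dimension formula.

**The bottom piece.** The $\Gamma$-invariants of the row $E_1^{*,0}$ form the augmented cochain complex of $\Gamma\backslash\mathcal B$. Thus $V_\emptyset^\Gamma=\widetilde H^{r-1}(\Gamma\backslash\mathcal B)$.

Pull (4) back to the Borel–Serre bordification $\overline D$. Its closed faces are contractible, and the resulting spectral sequence gives the identification
$$H^r(\overline D,\partial\overline D)=\widetilde H^{r-1}(\mathcal B)=\operatorname{Hom}(\mathrm{St},\mathbb C)$$
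used in Borel–Serre duality. By naturality, the edge map $V_\emptyset^\Gamma\to\operatorname{Hom}_\Gamma(\mathrm{St},\mathbb C)$ is pullback along $\mathcal B\to\Gamma\backslash\mathcal B$. This is the dual of $\mathrm{LS}$. ∎

## 7. Proof of Theorem B

Suppose that a cuspidal representation $\pi$ has $H^r(\mathfrak g,K;\pi_\infty)\ne0$. As in Proposition 5.2, $F$ has only one archimedean place. By Vogan–Zuckerman [VZ], $\pi_\infty=A_{\mathfrak q}$ for a proper $\theta$-stable parabolic subalgebra $\mathfrak q=\mathfrak l\oplus\mathfrak u$ with
$$R(\mathfrak q):=\dim(\mathfrak u\cap\mathfrak p_{\mathbb C})\le r.$$

**Type $A$.** The cuspidal cohomology of $\mathrm{SL}_n$ vanishes below degree $\lfloor n^2/4\rfloor$ over $\mathbb Q$, and below degree $\binom n2$ over an imaginary quadratic field [Cl, Lemme 3.14]. This forces $n\le3$ and $n=2$, respectively.

**Other complex groups, and exceptional groups.** For a complex simple group, $R(\mathfrak q)$ is the dimension of a flag variety of that group. This exceeds the rank outside type $A$. For the split real exceptional groups, $R(\mathfrak q)$ also exceeds the rank [VZ, Table 8.2].

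**Types $B,C,D$ over $\mathbb Q$.** It remains to exclude $B_r$ and $C_r$ for $r\ge3$, and $D_r$ for $r\ge4$. We first show that, up to triality, $\mathfrak q$ is the stabiliser of an isotropic line.

In type $C_r$, the Levi subgroup of $\mathfrak q$ is $\prod U(a_i,b_i)\times\mathrm{Sp}_{2r-2k}(\mathbb R)$, with $k=\sum(a_i+b_i)\ge1$. Then
$$2R(\mathfrak q)=k(2r+1-k)-2\sum a_ib_i\ \ge\ k(2r+1)-\tfrac32k^2 .$$
The right side is concave in $k$, and exceeds $2r$ at both $k=2$ and $k=r$. So $k=1$.

In types $B_r$ and $D_r$, the real Lie algebra is $\mathfrak{so}(p,r)$ with $p\in\{r,r+1\}$. The Levi subgroup is locally $\prod U(a_i,b_i)\times\mathrm{SO}(p-2a,r-2b)$, with $a=\sum a_i$ and $b=\sum b_i$. Then
$$R(\mathfrak q)=ar+bp-2ab-\sum a_ib_i\ \ge\ ar+bp-3ab .$$
If $ab=0$, this forces $a+b=1$. Otherwise $(a,b)\in[1,p/2]\times[1,r/2]$. At the corners of this rectangle the right side takes the values
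$$p+r-3,\qquad p(r-1)/2,\qquad r(p-1)/2,\qquad pr/4 .$$
All of these exceed $r$ when $p\ge5$. For $p=4$, checking the integer points leaves only $U(2,2)$ in type $D_4$. A triality automorphism, defined over $\mathbb Q$, takes that parabolic to the stabiliser of an isotropic line.

So we may assume that all elements of $\mathfrak u$ have rank at most $2$ in the standard representation $V$. We now use two results on Fourier coefficients.

* Among the rational nilpotent orbits supporting a nonzero Fourier coefficient of a cuspidal representation, a maximal one meets no Levi subalgebra of a proper rational parabolic. This is the global version of [GGS, Theorem B], proved in that paper.
* An orbit supporting a nonzero generalised Whittaker functional on $\pi_\infty$ lies in the associated variety of the annihilator of $\pi_\infty$ [Ma]. For $A_{\mathfrak q}$, this variety is contained in $G(\mathbb C)\cdot\mathfrak u$.

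Together they give a rational nilpotent element $e$, of rank at most $2$ on $V$, which lies in no such Levi subalgebra.

Complete $e$ to a rational $\mathfrak{sl}_2$-triple. Write $V=V_1\perp V_0$, where $V_0$ is the trivial isotypic part. We show that $V_0$ contains a hyperbolic plane.

* In the symplectic case this holds because $\dim V_1\le4<2r$.
* In the orthogonal case, $V_1$ is zero, split of dimension $4$, or the sum of a hyperbolic plane and a line $\ell$. In the first two cases $V_0$ has Witt index at least $r-2\ge1$. In the third, $\ell\perp V_0$ contains a totally isotropic plane, which meets $V_0$.

So $e$ kills a rational hyperbolic plane. It therefore lies in the Levi subalgebra of a proper rational parabolic, a contradiction. ∎

## 8. Proofs of the corollaries

**Corollary C.** By Theorem A, the dual of $\mathrm{LS}$ is injective. If $\mathcal O^\times$ is infinite, Theorem B gives $\mathcal C_S=0$ for all $S\neq\emptyset$, so it is bijective.

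Over any $F$, strong approximation and the Iwasawa decomposition identify $P_T(F)\backslash G(F)/G(\mathcal O)$ with the class group of $P_T/G_TN_T\cong\mathbb G_m^{r-|T|}$. Hence (1) and (5) give
$$\dim V_\emptyset^{G(\mathcal O)}=\sum_{T\subset\Delta}(-1)^{|T|}h^{r-|T|}=(h-1)^r.\tag{7}$$
This proves the last assertion. ∎

**Corollary D.** We have $G(\mathbb Q)=P_I(\mathbb Q)G(\mathbb Z)$, and $G(\mathbb Z)\to G(\mathbb Z/m)$ is surjective. The image of $P_I(\mathbb Z)$ has index $(\varphi(m)/2)^{r-|I|}$ in $P_I(\mathbb Z/m)$. So the number of double cosets in (1) is
$$(\varphi(m)/2)^{r-|I|}\,[G(\mathbb Z/m):P_I(\mathbb Z/m)].$$

Since $m\ge3$, the image of $\Gamma(m)\cap P_I(\mathbb Q)$ in $L_I(\mathbb Q)$ is the level $m$ subgroup of $G_I(\mathbb Z)$. So for $I=S\cup T$, each double coset contributes $\prod_{C\in\pi_0(S)}e_C$ to $\dim V_{S,T}^{\Gamma(m)}$. Theorem B shows that only the three listed types of $C$ occur. Now sum the formula of Theorem A over all ways of distributing the components of $I$ between $S$ and $T$. ∎

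**Corollary E.** If $h>1$, then (7) gives nonvanishing. For $d=-43,-67,-163$, the top cohomology of $\mathrm{SL}_2(\mathcal O)$ is nonzero [MPWY].

In the remaining cases $h=1$. Then $V_\emptyset^{G(\mathcal O)}=0$ by (7), and by (1)
$$V_{S,\emptyset}^{G(\mathcal O)}\subset\bigotimes_{C\in\pi_0(S)}H^{|C|}_{\rm cusp}(G_C(\mathcal O)).$$
We show that every factor vanishes. By Theorem B, we need only consider types $A_1,A_2,B_2$ over $\mathbb Z$, and type $A_1$ over the five Euclidean imaginary quadratic rings and for $d=-19$.

By Theorem A for $G_C$, each factor has dimension at most that of the top cohomology of $G_C(\mathcal O)$. This is zero in the Euclidean cases by [BSS]. It is also zero for $\mathrm{SL}_2$ when $d=-19$; see [MPWY, §1]. ∎

## References

[Ab] T. Abdelnaim, *Top-dimensional rational cohomology of the congruence subgroup $\Gamma_{0,n}^+(p)$*, arXiv:2605.23526.

[As] A. Ash, *Cohomology of subgroups of finite index of SL(3,Z) and SL(4,Z)*, Bull. AMS 83 (1977).

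[Bo] A. Borel, *Stable real cohomology of arithmetic groups II*, in Manifolds and Lie Groups, Birkhäuser, 1981.

[BG] A. Borel, H. Garland, *Laplacian and the discrete spectrum of an arithmetic group*, Duke Math. J. 50 (1983).

[BS] A. Borel, J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973).

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

[BH] B. Brück, Z. Himes, *Top-degree rational cohomology in the symplectic group of a number ring*, arXiv, 2023.

[BSS] B. Brück, Y. Santos Rego, R. J. Sroka, *On the top-dimensional cohomology of arithmetic Chevalley groups*, Proc. AMS (2024).

[CS] F. Capovilla-Searle, *On the top-degree cohomology groups of congruence subgroups of $\mathrm{Sp}_{2n}(\mathbb Z)$*, arXiv:2605.29010.

[CFP] T. Church, B. Farb, A. Putman, *Integrality in the Steinberg module and the top-dimensional cohomology of $\mathrm{SL}_n\mathcal O_K$*, Amer. J. Math. 141 (2019).

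[Cl] L. Clozel, *Motifs et formes automorphes*, in Automorphic Forms, Shimura Varieties, and L-functions I, Academic Press, 1990.

[De] T. Deng, *Vanishing near the virtual cohomological dimension of $\mathrm{SL}_n(\mathbb Z)$*, arXiv:2610.39960.

[Fr] J. Franke, *A topological model for some summand of the Eisenstein cohomology of congruence subgroups*, Progr. Math. 258 (2008).

[Ge] M. Gentili, *Steinberg module and top-dimensional cohomology for arithmetic Chevalley groups*, arXiv:2611.08381.

[GGS] R. Gomez, D. Gourevitch, S. Sahi, *Whittaker supports for representations of reductive groups*, Ann. Inst. Fourier 71 (2021).

[LSch] R. Lee, J. Schwermer, *Cohomology of arithmetic subgroups of $\mathrm{SL}_3$ at infinity*, J. Reine Angew. Math. 330 (1982).

[LSz] R. Lee, R. H. Szczarba, *On the homology and cohomology of congruence subgroups*, Invent. Math. 33 (1976).

[LiS] J.-S. Li, B. Sun, *Low degree cohomologies of congruence groups*, Sci. China Math. 62 (2019).

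[Ma] H. Matumoto, *Whittaker vectors and associated varieties*, Invent. Math. 89 (1987).

[MPP] J. Miller, P. Patzt, A. Putman, *On the top-dimensional cohomology groups of congruence subgroups of $\mathrm{SL}_n(\mathbb Z)$*, Geom. Topol. 25 (2021).

[MPWY] J. Miller, P. Patzt, J. C. H. Wilson, D. Yasaki, *Non-integrality of some Steinberg modules*, J. Topol. 13 (2020).

[Pa] U. Pal, *The top cohomology of principal congruence subgroups of special linear groups over Euclidean number rings*, arXiv:2605.05087.

[RS] J. Rohlfs, B. Speh, *Pseudo Eisenstein forms and the cohomology of arithmetic groups III*, Clay Math. Proc. 13 (2011).

[Sc] M. Scalamandre, *High-degree cohomology of congruence subgroups of $\mathrm{SL}_n(\mathcal O)$ via cohomology of $S$-arithmetic groups*, arXiv:2607.08600.

[Sch] J. Schwermer, *Kohomologie arithmetisch definierter Gruppen und Eisensteinreihen*, Lecture Notes in Math. 988, 1983.

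[VZ] D. Vogan, G. Zuckerman, *Unitary representations with non-zero cohomology*, Compositio Math. 53 (1984).

[Zu] S. Zucker, *$L_2$ cohomology of warped products and arithmetic groups*, Invent. Math. 70 (1982).
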